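\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\on}{\operatorname}
\newcommand{\wh}{\widehat}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\M}{{\mathfrak M}}
\newcommand{\p}{{\mathfrak p}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Good}{\on{Good}}

\begin{document}

\title[Good reduction and Teichm\"uller groups in genus zero]
{Good reduction and arithmetic Teichm\"uller groups in genus zero}
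\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an automorphism of the free profinite group of rank $n-1$ comes from the
arithmetic fundamental group of the moduli stack of $n$-punctured lines if and only if it
preserves good reduction of covers. For $n=3$, this describes the Galois group of $\QQ$:
up to permutations of $0,1,\infty$, it consists of the outer automorphisms of $\wh F_2$
which preserve, for each dessin, the primes of good reduction of its Jacobian. The proof
rests on a rigidity property of tame fundamental groups in characteristic $p\geq 5$.
\end{abstract}

\maketitle

\section*{Introduction and main results}

Let $n\geq 3$ and let $\M_n=[M_{0,n}/S_n]$ be the moduli stack over $\ZZ$ of curves of genus
$0$ with $n$ unordered punctures. The arithmetic Teichm\"uller group
$\cG_n:=\pi_1(\M_n\otimes\QQ)$ is an extension of the Galois group $G_\QQ$ by the profinite
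mapping class group $\wh\Gamma_{0,n}$; it contains the vertex groups of the profinite
Teichm\"uller groupoid $\wh T_{0,n}$. It acts by outer automorphisms on the geometric
fundamental group $\wh\pi_n$ of the $n$-punctured line, which is free profinite of rank $n-1$.
When $n=3$, we have $\cG_3=S_3\times G_\QQ$, and the action is faithful by Belyi's theorem.

Grothendieck asked for properties which single out $G_\QQ$ among the automorphisms of such
groups. Necessary conditions are given by the equations of Drinfeld's group
$\wh{\on{GT}}$ (\cite{Dr,Ih}), whose action on the $\wh T_{0,n}$ is due to Schneps and was
constructed categorically in \cite{En}. Whether they are sufficient is not known. The purpose
of this paper is to give a necessary and sufficient condition, for $G_\QQ$ and for all the
$\cG_n$.

Let $X$ be an $n$-punctured line over $\bar\FF_p$. There is a surjective specialization
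morphism from $\wh\pi_n$ to the tame fundamental group $\pi_1^t(X)$. Its kernel $K_X$ is
well-defined up to the action of $\cG_n$ (see Subsection \ref{sec:sp}). For an open normal
subgroup $H\subset\wh\pi_n$, we set
$$
\Good(H):=\{X\ |\ H\supset gK_X\text{ for some }g\in\cG_n\}.
$$
This is the set of punctured lines over the various $\bar\FF_p$ which carry a tame cover
deforming to a cover of type $H$.

\begin{theorem}\label{thm:1}
For $\alpha\in\on{Aut}(\wh\pi_n)$, the following are equivalent:

(a) the class of $\alpha$ lies in the image of $\cG_n\to\on{Out}(\wh\pi_n)$;

(b) $\Good(\alpha H)=\Good(H)$ for any open normal subgroup $H$;

(c) for infinitely many primes $p$, there is an $n$-punctured line $X_p$ over $\bar\FF_p$,
such that $X_p\in\Good(H)$ implies $X_p\in\Good(\alpha H)$ for any open normal subgroup $H$.
\end{theorem}

No compatibility of $\alpha$ with the punctures is assumed. When $n=3$, the condition can be
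expressed through Jacobians. An open subgroup $H\subset\wh\pi_3$ defines a dessin, hence a
projective curve over $\bar\QQ$, with Jacobian $J_H$. We denote by $P(H)$ the set of primes
$p$ such that $J_H$ has good reduction at some place of $\bar\QQ$ above $p$.

\begin{theorem}\label{thm:2}
For $\alpha\in\on{Aut}(\wh\pi_3)$, the following are equivalent, $H$ running over the open
normal subgroups:

(a) the class of $\alpha$ lies in $S_3\times G_\QQ$;

(b) for any $H$, $J_{\alpha H}$ is isogenous to a Galois conjugate of $J_H$;

(c) for any $H$, $P(\alpha H)=P(H)$;

(d) there is an infinite set of primes $P$, such that $P\cap P(H)\subset P(\alpha H)$ for any $H$.
\end{theorem}

The group $\wh{\on{GT}}$ embeds in $\on{Out}(\wh\pi_3)$ and fixes the three punctures. Therefore:

\begin{corollary}
An element of $\wh{\on{GT}}$ belongs to $G_\QQ$ if and only if it preserves $P(H)$ for any
regular dessin $H$.
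\end{corollary}

We do not prove that $\wh{\on{GT}}=G_\QQ$. The corollary shows that this equality is
equivalent to the invariance under $\wh{\on{GT}}$ of one classical invariant of dessins.
Theorems \ref{thm:1} and \ref{thm:2} are derived from the following statement, which takes up
most of the paper.

\begin{theorem}\label{thm:3}
Let $p\geq5$ and let $X,X'$ be hyperbolic curves of genus $0$ over $\bar\FF_p$. Any
isomorphism $\pi_1^t(X)\to\pi_1^t(X')$ is induced, up to an inner automorphism, by a unique
isomorphism of schemes $X\to X'$.
\end{theorem}

The closest earlier result is due to Tamagawa (\cite{Ta3}; see also \cite{Ta2,Ya}). He
proved that $X$ and $X'$ are isomorphic schemes as soon as their tame fundamental groups are
isomorphic. This does not control individual isomorphisms, which is what we need; for $n=3$
there is only one curve. We use his reconstruction of inertia subgroups, as well as his idea
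of reading coordinates from Hasse--Witt invariants of characters with variable ramification.
Other descriptions of Galois groups by automorphisms of fundamental groups use larger
categories of varieties (\cite{Po}) or tempered fundamental groups (\cite{An}).

The proof of Theorem \ref{thm:3} goes as follows. Let $Z$ be a cover of $X$, and pull it back
by the Kummer cover $s^N=t$. We show that for a suitable $Z$, the ordinarity of a twist by the
character attached to $(s-1)^2(s-\zeta)$ is an algebraic condition on $\zeta\in\mu_N$, which
does not depend on $N$ (Section \ref{sec:2}). As any $\zeta\in\bar\FF_p^\times$ is a root of
unity, the fundamental group determines the values of a rational function at many torsion
points of the Jacobian of $Z$. For a generic choice of coefficients (Section \ref{sec:3}), this
forces the given isomorphism to be algebraic on Jacobians (Section \ref{sec:4}). The tools are
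Raynaud's bundle of exact forms (\cite{Ra}), the filtration argument by which Joshi proved its
stability (\cite{Jo}), generic vanishing in the manner of Faltings (\cite{Fa}), and the
construction of Frobenius-periodic bundles by Ducrohet and Mehta (\cite{DM}).

\section{Tame covers in characteristic $p$}\label{sec:1}

In Sections \ref{sec:1}--\ref{sec:4}, $p\geq5$, $k=\bar\FF_p$, and $F$ is the absolute
Frobenius. For an abelian variety $A$, we denote by $A\{p'\}$ the group of its points of order
prime to $p$.

\subsection{Hasse--Witt invariants}

Let $Y$ be a smooth projective connected curve over $k$ and let $Q=p^m$. A continuous
representation $\rho$ of $\pi_1(Y)$ over $\FF_Q$ gives rise to a vector bundle $W$, which is
trivial on a finite \'etale cover, together with an isomorphism $F^{m*}W\simeq W$. We write
$u\mapsto u^Q$ for the resulting semilinear endomorphism of $W$. Any bundle with
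$F^{m*}W\simeq W$ arises in this way (\cite{LS}). The construction is compatible with tensor
products, and identifies $\Hom(\pi_1(Y),k^\times)$ with $\on{Jac}(Y)\{p'\}$.

Let $h$ be an invertible function on a dense open subset $Y^\circ\subset Y$. The solutions of
$u=hu^Q$ define a Kummer character $\kappa_h:\pi_1^t(Y^\circ)\to\FF_Q^\times$. Write
$\on{div}h=D-(Q-1)E$, where the coefficients of $D$ lie in $[0,Q-2]$.

\begin{lemma}\label{lem:HW}
We have $\dim_{\FF_Q}H^1(\pi_1^t(Y^\circ),\rho\otimes\kappa_h)\leq\dim_kH^1(Y,W(-E))$, with
equality if and only if $\Phi:u\mapsto hu^Q$ is bijective on $H^1(Y,W(-E))$.
\end{lemma}

{\em Proof.} In the \'etale topology, $1-\Phi$ is a surjective endomorphism of $W(-E)$ with
kernel $j_*(\rho\otimes\kappa_h)$, where $j:Y^\circ\to Y$. It is also surjective on the
finite-dimensional space $H^0(Y,W(-E))$. So $H^1(Y,j_*(\rho\otimes\kappa_h))$ is the set of
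fixed points of $\Phi$ on $H^1(Y,W(-E))$, whose dimension is that of the largest subspace on
which $\Phi$ is bijective. On the other hand, this group consists of the classes on $Y^\circ$
which vanish on all inertia groups. As tame inertia groups have order prime to $p$, it is
$H^1(\pi_1^t(Y^\circ),\rho\otimes\kappa_h)$.
\hfill\qed\medskip

\subsection{Inertia groups}

Let $X,X'$ be as in Theorem \ref{thm:3}. Set $\Pi:=\pi_1^t(X)$, $\Pi':=\pi_1^t(X')$, and fix an
isomorphism $\beta:\Pi\to\Pi'$. By \cite{Ta3}, \S5 (in particular Theorem 5.2), $\beta$ maps
the inertia subgroups of $\Pi$ onto those of $\Pi'$, and these subgroups are in bijection with
the cusps of the universal tame covers. So covers which correspond under $\beta$ have the same
degree, ramification indices and genus, and $\beta$ induces a bijection between their cusps,
compatible with deck transformations. We denote corresponding objects by a prime. We choose
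coordinates $x,x'$ on $X,X'$ such that $0,1,\infty$ are cusps which correspond under $\beta$.

Each inertia group is canonically isomorphic to $\prod_{l\neq p}\ZZ_l(1)$, and $\Pi^{ab}$ is the
quotient by the diagonal of the sum of these groups over the cusps. It follows that $\beta$
acts on all inertia groups through a single $\lambda\in\prod_{l\neq p}\ZZ_l^\times$. The
following is also due to Tamagawa; we include a short proof.

\begin{lemma}\label{lem:lambda}
$\lambda$ lies in the closure of $p^\ZZ$.
\end{lemma}

{\em Proof.} Let $a,b\in[1,Q-2]$. Apply Lemma \ref{lem:HW} to $Y=\PP^1$, $\rho=1$ and
$h=x^{Q-1-a}(1-x)^{Q-1-b}$. If $a+b\geq Q-1$, then $\deg E=1$ and $H^1$ vanishes. Otherwise
$\deg E=2$, and $\Phi$ is given by the coefficient of $x^{Q-1}$ in $h$, which is
$\pm\binom{a+b}{a}$ modulo $p$. So $H^1(\Pi,\kappa_h)\neq0$ if and only if $a+b<Q-1$ and the
addition of $a$ and $b$ in base $p$ has no carry. The set of such pairs, viewed modulo $Q-1$, is
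stable under multiplication by $\lambda$. Hence so is the set of their sums, whose complement
among the nonzero classes is the set of powers of $p$. Therefore $\lambda$ is a power of $p$
modulo $Q-1$, for any $Q$.
\hfill\qed\medskip

Replacing $X'$ by its conjugate under an automorphism of $k$, we assume from now on that
$\lambda=1$.

\subsection{A cofinal family of covers}\label{sec:covers}

Let $e$ be prime to $p$, with $(e-1)^2-2>10p$. Let $U$ be the cover of genus $0$ of $X$ given by
$x=(1-w^e)^e$. It has $e$ points of index $e$ over $x=0$, and $e(e-1)$ points of index $1$ over
$x=1$. Call a Galois tame cover of $X$ {\em large} if it is ramified at all cusps and if, for
some such $e$, it dominates $U$ and has ramification index $e$ over $x=0$. The Galois closure of
$U$ has index $e$ over $x=0$. By Abhyankar's lemma, any tame cover is therefore dominated by a
large one.

Let $Z$ be the smooth projective model of a large cover, $g$ its genus, and $d$ the degree of
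$f:Z\to U$ (we identify $U$ with its projective model). Then $f$ is \'etale over the $e$ points
above $x=0$, and has index at least $e$ over $e(e-1)$ other points. So
$2g-2\geq d((e-1)^2-2)$. We choose a coordinate $t$ on $U$ for which three of the points above
$x=0$ are $0,1,\infty$. Then
\begin{equation}\label{eq:large}
f:Z\to\PP^1\text{ is \'etale over }t=0,1,\infty,\quad\text{and}\quad g-1>5pd.
\end{equation}
We normalize the coordinate of $U'$ by the corresponding cusps. Then (\ref{eq:large}) also holds
for $f':Z'\to\PP^1$, with the same $g$ and $d$.

\section{Bundles of exact forms}\label{sec:2}

In this section and the next one, $f:Z\to\PP^1$ satisfies (\ref{eq:large}).

\subsection{The bundle $B$}

Let $C:F_*\Omega_Z\to\Omega_Z$ be the Cartier operator and let $B$ be its kernel, the sheaf of
locally exact forms. A function $u$ acts on it by $\eta\mapsto u^p\eta$. It has rank $p-1$ and
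$\chi(B)=0$ (\cite{Ra}). For a rational form $\eta$ and $y\in Z$, set
$v_y(\eta):=\on{ord}_y(\eta)+1$. On the nonzero rational sections of $B$, $v_y$ takes exactly the
values prime to $p$. We denote by $B_y^{\geq i}$ the lattice defined by $v_y\geq i$; thus
$B_y=B_y^{\geq1}$.

\begin{lemma}\label{lem:B}
Let $V=k^\nu$ and let $\cF$ be a subbundle of $B\otimes V$. Then either $\cF=B\otimes\cU$ for a
subbundle $\cU\subset\cO_Z\otimes V$, or $\chi(\cF)<-3pd$.
\end{lemma}

{\em Proof.} Let $z$ be a local coordinate and $\partial=d/dz$. The maps
$c_i:a\otimes u\,dz\mapsto a\,\partial^{i-1}u$, for $i=1,\ldots,p-1$, are local coordinates on
$F^*B$. The equations $c_1=\cdots=c_{i-1}=0$ define a global filtration of $F^*B$, with graded
pieces $\Omega_Z^{\otimes i}$. The canonical connection satisfies
$c_i\circ\nabla_\partial=\partial\circ c_i-c_{i+1}$. As $F^*\cF$ is stable under $\nabla$, its
graded pieces, which are subsheaves of $\Omega_Z^{\otimes i}\otimes V$, have ranks
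$r_1\geq\cdots\geq r_{p-1}$. We get $p\deg\cF\leq(2g-2)\sum ir_i$, so
$$
\chi(\cF)\leq\frac{g-1}{p}\sum_i(2i-p)r_i\leq-\frac{p-2}{p}(g-1)(r_1-r_{p-1}).
$$
If $r_1>r_{p-1}$, this is less than $-3pd$ by (\ref{eq:large}).

Assume now that all the $r_i$ are equal, and work at the generic point. Let $S$ be the span of
$\cF$ in the space of $\nu$-tuples of forms, for the usual multiplication by functions; it has
dimension $r_1$. Write $C(S)=\cU\,dz$, where $\cU$ is a subspace of $k(Z)^\nu$. The identity
$\omega=\sum_{i=0}^{p-1}z^{p-1-i}(C(z^i\omega)/dz)^pdz$ shows that $S$ lies in the span of the
$u^pdz$, $u\in\cU$. So $\dim\cU\geq r_1$. Now $\cF$ has rank $(p-1)r_1$ and lies in the kernel of
$C_{|S}$, which has rank $pr_1-\dim\cU$. Therefore $\dim\cU=r_1$, both inclusions are
equalities, and $\cF=B\otimes\cU$.
\hfill\qed\medskip

\subsection{The bundles $\cA_a$ and $\cB_\xi$}

For $a\in\ZZ$, let $\cA_a$ be the sheaf of rational sections of $B$ such that $v\geq a+1$ over
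$0$, $v\geq-a$ over $\infty$, and $v\geq1$ elsewhere. Multiplication by $t^p$ identifies $\cA_a$
with $\cA_{a+p}$, and $\chi(\cA_a)=0$.

For $\xi\in k$, let $\cB_\xi$ be the sheaf of triples $(\eta_1,\eta_2,\eta_3)$ of rational
sections of $B$, regular away from $f^{-1}(\infty)$, such that
\begin{equation}\label{eq:Bxi}
\begin{gathered}
v(\eta_j)\geq j\text{ over }0,\qquad v(\eta_j)\geq-j\text{ over }\infty,\\
v(\eta_1+\eta_2+\eta_3)\geq3\quad\text{and}\quad v(\xi^p\eta_3-\eta_1)\geq2\text{ over }1.
\end{gathered}
\end{equation}
The last condition is linear in $\xi$ for the $\cO_Z$-module structure. So the $\cB_\xi$ extend
to a family over $\PP^1$, which is the kernel of a surjection from a constant bundle onto
$\cO_{f^{-1}(1)}\boxtimes\cO(1)$. We denote by $\cB_{\xi+\epsilon}$ the extension of $\cB_\xi$ by
itself obtained by restricting this family to the first neighborhood of $\xi$.

Set $V=k^3$, and define flags $P_c\subset\Lambda_c\subset V$, for $c=0,1,\infty$, by
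$$
\Lambda_0=\{u_3=0\},\quad\Lambda_\infty=\{u_1=0\},\quad\Lambda_1=\{u_1+u_2+u_3=0\},
$$
$$
P_0=k(1,0,0),\quad P_\infty=k(0,0,1),\quad P_1=k(\xi,-1-\xi,1).
$$
With $i_0=i_1=3$ and $i_\infty=-1$, the stalk of $\cB_\xi$ at a point $y$ over $c$ is
\begin{equation}\label{eq:stalk}
B_y^{\geq i_c}\otimes V+B_y^{\geq i_c-1}\otimes\Lambda_c+B_y^{\geq i_c-2}\otimes P_c.
\end{equation}
Since $p\geq5$, none of the integers $i_c,i_c-1,i_c-2$ is divisible by $p$. It follows that
$\chi(\cB_\xi)=0$. We set $\Sigma:=\PP^1-\{0,-1,\infty\}$.

\begin{proposition}\label{prop:stable}
1) $\cA_a$ is stable. $\cB_\xi$ is semistable for any $\xi\in\PP^1$, and stable for
$\xi\in\Sigma$.

2) The bundles $\cB_\xi$, $\xi\in\Sigma$, are pairwise non-isomorphic, and the extensions
$\cB_{\xi+\epsilon}$, $\xi\in\Sigma$, do not split.
\end{proposition}

{\em Proof.} We may assume $0\leq a<p$. Each of the bundles $\cA_a$, $\cB_\xi$,
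$\cB_\xi\oplus\cB_{\xi'}$, $\cB_{\xi+\epsilon}$ has the generic fibre of some $B^\nu$, and
exceeds its intersection with $B^\nu$ by a length at most $\max(p-1,12)d<3pd$. By Lemma
\ref{lem:B}, a subbundle with $\chi\geq0$ of one of them is generically of the form
$B\otimes\cU$. This proves that $\cA_a$ is stable.

Let $\cU\subset\cO_Z\otimes V$ have rank $1$ or $2$ and degree $-\delta$, and let
$\cF\subset\cB_\xi$ be the subbundle generically equal to $B\otimes\cU$. By (\ref{eq:stalk}),
$$
\chi(\cF)=-(p-1)\delta-3d\on{rk}\cU+\sum_c\sum_{f(y)=c}
\big(\dim(\cU_y\cap\Lambda_c)+\dim(\cU_y\cap P_c)\big).
$$
In both ranks, this equals $-(p-1)\delta-3d+I$, where $I$ counts incidences: a point $y$ over
$c$ contributes $1$ for each of $\Lambda_c,P_c$ which contains $\cU_y$ or is contained in it.

In $\PP(V)$, the three lines $\Lambda_c$ are not concurrent and the three points $P_c$ are
distinct. The point $P_c$ lies on no line other than $\Lambda_c$, except for $P_1$ when
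$\xi=0,\infty$. The three points are collinear only when $\xi=-1$. So a constant $\cU$ satisfies
at most three of the six incidence conditions, and at most two if $\xi\in\Sigma$. This gives
$\chi(\cF)\leq0$, resp.\ $\chi(\cF)<0$. A non-constant $\cU$ defines a map of degree $\delta$ from
$Z$ to $\PP(V)$ or to its dual, in which the conditions define three distinct lines and three
points. The image lies in at most one of these lines, and each of the other conditions holds at
no more than $\min(\delta,d)$ points. So $I\leq d+5\min(\delta,d)\leq2d+4\delta$, and
$\chi(\cF)\leq-d$. This proves 1).

The graph of an isomorphism $\cB_\xi\to\cB_{\xi'}$ is a subbundle with $\chi=0$, so the
isomorphism is given by a matrix $M$ of rational functions. A pole of $M$ would lower $v$ by at
least $p$, which is excluded by (\ref{eq:stalk}) over $0,1,\infty$ and is impossible elsewhere.
So $M$ is constant, and takes the flags attached to $\xi$ to those attached to $\xi'$. Since it
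preserves $P_0$, $P_\infty$ and $\Lambda_0\cap\Lambda_\infty$, it is diagonal; since it preserves
$\Lambda_1$, it is scalar. Hence $\xi=\xi'$. In the same way, a splitting of
$\cB_{\xi+\epsilon}$ is given by a constant matrix $1+\epsilon M$, which takes the flags of
$\xi$ to those of $\xi+\epsilon$. This matrix is again scalar, a contradiction.
\hfill\qed\medskip

\subsection{Kummer covers}

Let $N>p$ satisfy $N\equiv1$ mod $p$, and let $Z_N\to Z$ be the cover $s^N=t$. By
(\ref{eq:large}), $Z_N$ is smooth and connected, and is \'etale over $s=\infty$ and over
$s\in\mu_N$. Let $E$ be its fibre over $s=\infty$. For $\zeta\in\mu_N-\{1\}$, set
$h_\zeta:=(s-1)^2(s-\zeta)$.

Let $W$ be a bundle of rank $r$ on $Z$, attached to a representation of $\pi_1(Z)$. For $h=1$ or
$h=h_\zeta$, we have a semilinear map
$$
\varphi_h:H^1(Z_N,W(-E))\to H^1(Z_N,(F^*W)(-E)),\quad u\mapsto hu^p.
$$
Both spaces have dimension $r(g(Z_N)-1+d)$, as the corresponding $H^0$ vanish.

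\begin{proposition}\label{prop:test}
1) $\varphi_1$ is bijective if and only if $\Hom(W,\cA_a)=0$ for any $a$.

2) Assume that this is the case, and write $\zeta=\xi^p$. Then $\varphi_{h_\zeta}$ is bijective
if and only if $\Hom(W,\cB_\xi)=0$.
\end{proposition}

The point of this statement is that the conditions do not involve $N$.\medskip

{\em Proof.} Let $b\in\{0,3\}$ be the degree of $h$. The Serre dual of $\varphi_h$ is
$\omega\mapsto C(h\omega)$, defined on $H^0(Z_N,\Omega(E)\otimes F^*W^\vee)$. Setting
$\psi=h\omega$, we identify its kernel with the space of $F^*W^\vee$-valued forms $\psi$ on
$Z_N$, regular away from $E$ and divisible there by $h$, such that $v(\psi)\geq-b$ along $E$ and
$C\psi=0$.

Write $\psi=\sum_{j=1}^N(s/t)^j\eta_j$, where the $\eta_j$ are $F^*W^\vee$-valued rational forms
on $Z$. We have $s/t=z^p$ with $z=s^{(1-N)/p}$, and $z,\ldots,z^N$ are linearly independent over
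$k(Z)$. So $C\psi=0$ if and only if each $\eta_j$ is a rational section of $B\otimes W^\vee$.

Away from $0$ and $\infty$, $\psi$ is regular if and only if the $\eta_j$ are. Over $0$ and
$\infty$, the $j$th term of $\psi$ has valuation $j+N(v(\eta_j)-j)$ and $-j+N(v(\eta_j)+j)$
respectively, and these are distinct modulo $N$ for distinct $j$. The conditions on $\psi$ at
these points are therefore
$$
v(\eta_j)\geq j\text{ over }0,\qquad
v(\eta_j)\geq\begin{cases}-j&\text{if }j\leq b\\1-j&\text{if }j>b\end{cases}\text{ over }\infty.
$$
For $j>b$, they mean that $\eta_j\in\Hom(W,\cA_{j-1})$. This proves 1).

In the situation of 2), we get $\eta_j=0$ for $j>3$. As $s/t$ is a $p$th power, we have
$s/t\equiv\theta$ modulo $(s-\theta)^p$ for $\theta\in\mu_N$. So $\psi$ is divisible by
$h_\zeta$ if and only if, over $t=1$, we have $v(\eta_1+\eta_2+\eta_3)\geq3$ and
$v(\eta_1+\zeta\eta_2+\zeta^2\eta_3)\geq2$. Given the first condition, the second one is
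equivalent to $v((1-\zeta)(\eta_1-\zeta\eta_3))\geq2$. These are the conditions (\ref{eq:Bxi}).
\hfill\qed\medskip

\section{Generic periodic bundles}\label{sec:3}

\subsection{Determinants}

Let $W$ be a bundle of rank $r$ and degree $0$ on $Z$. The determinant of the cohomology of the
family $W^\vee\otimes\cB_\xi$ is a section $\tau_W\in H^0(\PP^1,\cO(rd))$, defined up to a
nonzero scalar. It vanishes at $\xi$ if and only if $\Hom(W,\cB_\xi)\neq0$.

Let $J$ be the Jacobian of $Z$ and $\theta$ its principal polarization. As $L$ varies in $J$,
the $\tau_{W\otimes L}$ form a section of a line bundle $\mathcal L\boxtimes\cO(rd)$ on
$J\times\PP^1$. The bundle $\mathcal L$ is algebraically equivalent to $3(p-1)r\,\theta$
(\cite{Ra}, 1.8). If $\tau_W(\xi)\neq0$, the equation $\tau_{W\otimes L}(\xi)=0$ thus defines a
divisor $\Theta_{W,\xi}\subset J$ in this class.

\subsection{Genericity}

Let $\cN$ be the moduli space of stable bundles of rank $r$ and degree $0$ on $Z$. It is smooth
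and irreducible, and carries a universal bundle \'etale locally.

\begin{lemma}\label{lem:codim}
Let $\cF$ be a vector bundle on $Z$. The set of $W\in\cN$ which admit a surjection onto $\cF$
has codimension at least $\dim\on{End}\cF-r\chi(\cF)$.
\end{lemma}

{\em Proof.} Let $u:W\to\cF$ be surjective and set $m:=\dim\Hom(W,\cF)$; then
$m\geq\dim\on{End}\cF$. Consider the reduced locally closed subvariety of $\cN$ on which
$\dim\Hom(-,\cF)=m$. Along it, $\Hom(-,\cF)$ commutes with base change, so $u$ deforms in any
tangent direction. Its tangent space at $W$ therefore lies in the kernel of
$u_*:\on{Ext}^1(W,W)\to\on{Ext}^1(W,\cF)$. This map is surjective, and its target has dimension
$m-r\chi(\cF)$.
\hfill\qed\medskip

We fix two distinct points $\xi_1,\xi_2\in\Sigma$.

\begin{proposition}\label{prop:generic}
For $r$ large enough, there is a dense open subset $\cN^0\subset\cN$ whose points $W$ satisfy:

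(i) $\Hom(W,\cA_a)=0$ for any $a$;

(ii) $\tau_W$ has $rd$ distinct zeros, all of them in $k-\{0,1,\xi_1,\xi_2\}$;

(iii) $\Theta_{W,\xi_1}$ and $\Theta_{W,\xi_2}$ have no common component.
\end{proposition}

{\em Proof.} Consider the bounded family of bundles consisting of the $\cA_a$, of the $\cB_\xi$,
$\cB_\xi\oplus\cB_{\xi'}$, $\cB_{\xi+\epsilon}$ for $\xi,\xi'\in\Sigma$, and of the stable
factors of $\cB_0,\cB_{-1},\cB_\infty$. All its members $\cE$ are semistable with $\chi=0$.
Their subsheaves of nonnegative degree are parametrized by a scheme of finite type; let $c$ be
its dimension, and take $r\geq c+2$. The image of a morphism $W\to\cE$ has nonnegative degree.
By Lemma \ref{lem:codim}, the $W$ for which some such image has $\chi<0$ lie in a closed subset
of codimension at least $r-c\geq2$. We discard this subset, so that all images have $\chi=0$.

If $\cE$ is stable, a nonzero morphism $W\to\cE$ is then surjective. By Lemma \ref{lem:codim},
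$\Hom(W,\cE)=0$ for generic $W$. This gives (i), and shows that $\tau_W$ is generically nonzero
at each of $0,\pm1,\infty,\xi_1,\xi_2$.

If $\tau_W(\xi_1)=\tau_W(\xi_2)=0$, there is a morphism $W\to\cB_{\xi_1}\oplus\cB_{\xi_2}$ with
nonzero components. It is surjective, since the two summands are stable and non-isomorphic. By
Lemma \ref{lem:codim}, this happens in codimension at least $2$. The tensor product map
$\cN\times J\to\cN$ is flat, so for generic $W$, the same condition on $W\otimes L$ has
codimension at least $2$ in $J$. This gives (iii).

Assume finally that $\tau_W$ vanishes to order at least $2$ at $\xi\in\Sigma$. If
$\dim\Hom(W,\cB_\xi)\geq2$, two independent morphisms define a surjection
$W\to\cB_\xi\oplus\cB_\xi$. Otherwise, a nonzero morphism $W\to\cB_\xi$ lifts to
$\cB_{\xi+\epsilon}$, and the lift is surjective since this extension does not split. In both
cases the target has at least two independent endomorphisms, so the condition has codimension at
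least $2$ for each $\xi$. As $\Sigma$ is a curve, the generic $\tau_W$ has no multiple zero. This
gives (ii).
\hfill\qed\medskip

\subsection{Periodic points}

We fix $r$ large and prime to $p$. We will use two known results. The first one is that
$W\mapsto F^*W$ is a dominant rational map $\cN\dashrightarrow\cN$ (\cite{Os}, Theorem A.6; the
determinant is dealt with by the surjectivity of $p:J\to J$). The second one is Hrushovski's
theorem (\cite{Va}, Theorem 0.1): if $T$ is an irreducible $k$-variety defined over $\FF_q$,
with Frobenius morphism $\phi$, and if $T'\to T\times T$ is a morphism from an irreducible
variety with both components dominant, then its image meets the graph of $\phi^m$ for $m$ large.

\begin{lemma}\label{lem:periodic}
There is a representation $\rho$ of $\pi_1(Z)$ over a finite field, whose bundle $W$ satisfies
$F^{i*}W\in\cN^0$ for any $i\geq0$.
\end{lemma}

{\em Proof.} Let $Z$ and $\cN^0$ be defined over $\FF_q$. Applying Hrushovski's theorem to the
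graph of $F^*$ in $\cN^0\times\cN^0$, we get $W\in\cN^0$ with $F^*W\simeq\phi^m(W)$. As $F^*$
commutes with $\phi$, we have $F^{i*}W\simeq\phi^{mi}(W)\in\cN^0$. This sequence is periodic, so
$W$ comes from a representation.
\hfill\qed\medskip

We fix $\rho$ and $W$. We say that $L\in J\{p'\}$ is {\em generic} if
$F^{i*}(W\otimes L)\in\cN^0$ for any $i\geq0$. In particular, $L=0$ is generic.

\begin{lemma}\label{lem:density}
The proportion of generic points in $J[p^m-1]$ tends to $1$ as $m\to\infty$.
\end{lemma}

{\em Proof.} There are finitely many bundles $F^{i*}W$, so there is a divisor $\Delta\subset J$
such that $F^{i*}W\otimes L\in\cN^0$ for any $i$ and any $L\notin\Delta$. Set $\nu=p^m-1$. For a
symmetric very ample bundle, the divisor $\nu_*\Delta$ has degree $\nu^{2g-2}\deg\Delta$. Its
multiplicity at $0$ is at least $|\Delta\cap J[\nu]|$, so
$|\Delta\cap J[\nu]|\leq\nu^{2g-2}\deg\Delta$. A point $L\in J[\nu]$ is generic unless one of
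$L,pL,\ldots,p^{m-1}L$ lies in $\Delta$. So at most $m\nu^{2g-2}\deg\Delta$ of the $\nu^{2g}$
points are not generic.
\hfill\qed\medskip

\section{Rigidity in characteristic $p$}\label{sec:4}

Let $Z$ be a large cover of $X$ and $Z'$ the corresponding cover of $X'$. As $\beta$ preserves
inertia, it induces an isomorphism $\pi_1(Z)\to\pi_1(Z')$. It therefore takes $\rho$ to a
representation $\rho'$, with bundle $W'$ on $Z'$, and induces an isomorphism
$J\{p'\}\to J'\{p'\}$, which we denote by $L\mapsto L'$. No genericity is assumed for $W'$.

\subsection{Comparison of determinants}

\begin{proposition}\label{prop:compare}
If $L$ is generic, then $\tau_{W'\otimes L'}$ is a nonzero multiple of $\tau_{W\otimes L}$.
\end{proposition}

{\em Proof.} Let $\rho_L$ be the representation attached to $W\otimes L$. Choose $m_0$ such that
it is defined over $\FF_{p^{m_0}}$, and set $m:=2m_0$, $Q:=p^m$. Let $\xi\in k-\{0,1\}$ and
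$\zeta:=\xi^p$. Choose $N>p$ with $N\equiv1$ mod $p$ and $\zeta^N=1$. Set
$h:=h_\zeta^{p^{m-1}}$.

The cover $U_N\to U$ given by $s^N=t$, and the identification of its group with $\mu_N$, are
determined by inertia. Since $\lambda=1$, $\beta$ takes this cover to $U'_N$, and the bijection
between the cusps over $t=1$ is $\mu_N$-equivariant. After rescaling the coordinate of $U'_N$ by
a root of unity, this bijection preserves $s$. A character of a curve of genus $0$ is determined
by its restrictions to the inertia groups. Hence $\beta$ takes $\kappa_h$ to the character of
$U'_N$ given by the same formula. It follows that the groups $H^1(-,\rho_L\otimes\kappa_h)$,
computed over the preimages of $X$ in $Z_N$ and of $X'$ in $Z'_N$, have the same dimension.

Now apply Lemma \ref{lem:HW}. As $3p^{m-1}<Q-1$, the divisor $E$ of that lemma is the fibre over
$s=\infty$, and the upper bound is $r(g(Z_N)-1+d)$ on both sides. So the operator
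$\Phi:u\mapsto hu^Q$ is bijective for $Z$ if and only if it is bijective for $Z'$. This operator
is the composite of $\varphi_{h_\zeta}$ for $W\otimes L$ and of the maps $\varphi_1$ for the
$F^{i*}(W\otimes L)$, $1\leq i<m$. The latter bundles include $W\otimes L$ itself, which occurs
for $i=m_0$.

On $Z$, all the maps $\varphi_1$ are bijective, by Propositions \ref{prop:test} and
\ref{prop:generic}. So $\Phi$ is bijective if and only if $\tau_{W\otimes L}(\xi)\neq0$. Taking
one such $\xi$, we see that the maps $\varphi_1$ on $Z'$ are bijective. By Proposition
\ref{prop:test}, 1), this property does not depend on $N$. Proposition \ref{prop:test}, 2) then
shows that $\tau_{W'\otimes L'}$ and $\tau_{W\otimes L}$ have the same zeros in $k-\{0,1\}$.
Both are sections of $\cO(rd)$, and the second one has $rd$ distinct zeros in this set.
\hfill\qed\medskip

\subsection{Comparison of Jacobians}

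\begin{proposition}\label{prop:jac}
The map $L\mapsto L'$ is the restriction of an isomorphism of principally polarized abelian
varieties $J\to J'$.
\end{proposition}

{\em Proof.} Let $A\subset J\times J'$ be the Zariski closure of the graph of $L\mapsto L'$. This
graph is a divisible group, so $A$ is an abelian subvariety. The projections $\pi:A\to J$ and
$\pi':A\to J'$ are surjective, hence faithfully flat.

The pairs $(L,L')$ with $L$ generic are dense in $A$. Indeed, let $A_1\subset A$ be a proper
closed subset. As the graph is dense, it contains points $a_1,\ldots,a_\nu$ with
$\bigcap_j(A_1-a_j)=\emptyset$. Then in any finite subgroup containing the $a_j$, a proportion
at least $1/\nu$ of the points lies outside $A_1$. By Lemma \ref{lem:density}, $A_1$ does not
contain all the generic pairs.

Set $\Theta_i:=\Theta_{W,\xi_i}$ and $\Theta'_i:=\Theta_{W',\xi_i}$; the latter are divisors by
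Proposition \ref{prop:compare} for $L=0$. Let $R$ be the rational function
$L\mapsto\tau_{W\otimes L}(\xi_1)/\tau_{W\otimes L}(\xi_2)$ on $J$, and define $R'$ on $J'$ in
the same way, using the same trivializations of $\cO(rd)$ at $\xi_1,\xi_2$. Proposition
\ref{prop:compare} and the density just proved give $\pi^*R=\pi'^*R'$. By Proposition
\ref{prop:generic}, (iii), the divisor of zeros of $R$ is $\Theta_1$. That of $R'$ is some
$D'\leq\Theta'_1$. By flatness,
$$
\pi^*\Theta_1=\pi'^*D'.
$$

The group scheme $\ker\pi'$ is contained in $J\times0$ and leaves $\pi^*\Theta_1$ invariant. As
$\pi$ is faithfully flat, it leaves $\Theta_1$ invariant. So it is contained in the kernel of the
polarization defined by $\Theta_1$, which is $J[3(p-1)r]$. It is therefore finite and \'etale, of
order prime to $p$. Hence $\dim A=g$. Counting torsion points, we see that the graph of
$L\mapsto L'$ is the whole of $A\{p'\}$. It meets $J\times0$ trivially, so $\ker\pi'=0$.

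We obtain an isogeny $\psi:=\pi\pi'^{-1}:J'\to J$, such that $\psi(L')=L$ and
$\psi^*\Theta_1=D'\leq\Theta'_1$. Effective divisors on abelian varieties are nef, so
$$
(\Theta'_1)^g\geq\deg\psi\cdot\Theta_1^g+(\Theta'_1-D')\cdot(D')^{g-1}.
$$
Since $(\Theta'_1)^g=\Theta_1^g$ and $D'$ is ample, we get $\deg\psi=1$ and $D'=\Theta'_1$. So
$\psi$ is an isomorphism and $\psi^*\theta=\theta'$.
\hfill\qed\medskip

\subsection{Proof of Theorem \ref{thm:3}}

Let $G,G'$ be the groups of the covers $Z,Z'$. By Proposition \ref{prop:jac} and Torelli's
theorem, $L\mapsto L'$ is induced, up to sign, by an isomorphism $\sigma:Z\to Z'$. The map
$L\mapsto L'$ is equivariant with respect to $\beta:G\to G'$, and $\on{Aut}Z'$ acts faithfully
on $J'$. So $\sigma\gamma\sigma^{-1}=\beta(\gamma)$ for any $\gamma\in G$. Therefore $\sigma$
descends to an isomorphism between the quotients. This isomorphism preserves the branch loci, so
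it restricts to an isomorphism $X\to X'$.

For any large cover $Z$, the finite set of isomorphisms $Z\to Z'$ which induce $\beta:G\to G'$
is thus nonempty. These sets form a projective system, indexed by a cofinal family of covers. An
element of its limit is an isomorphism of universal tame covers, lying over an isomorphism
$X\to X'$ and inducing $\beta$. This proves the existence.

If an automorphism of the scheme $X$ induces an inner automorphism of $\Pi$, then it has
$\lambda=1$, so it is $k$-linear. It also fixes the cusps, so it is the identity. This proves
Theorem \ref{thm:3}.

\section{Return to characteristic zero}\label{sec:5}

\subsection{Specialization}\label{sec:sp}

Let $X$ be an $n$-punctured line over $k=\bar\FF_p$. Let $\cO^{sh}$ be the strict henselization
of $\M_n$ at the corresponding geometric point, and let $\bar\eta$ be a geometric generic point
of $\on{Spec}\cO^{sh}$. A path from $\bar\eta$ to the base point of $\M_n\otimes\QQ$ identifies
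$\wh\pi_n$ with the fundamental group of the universal curve over $\bar\eta$. By \cite{SGA},
XIII.2, we obtain a surjection $\wh\pi_n\to\pi_1^t(X)$, which induces an isomorphism of maximal
prime-to-$p$ quotients. Its kernel is $K_X$. Changing the path replaces $K_X$ by a
$\cG_n$-conjugate. We denote by $\wh\pi_n^{(p')}$ the maximal prime-to-$p$ quotient of $\wh\pi_n$.

\begin{lemma}\label{lem:lift}
The outer automorphism of $\pi_1^t(X)$ defined by an automorphism of the scheme $X$ is induced by
an element of $\cG_n$ which preserves $K_X$.
\end{lemma}

{\em Proof.} An automorphism of the scheme $X$ is an automorphism of $\on{Spec}k$ over $\M_n$. It
extends to an automorphism of $\on{Spec}\cO^{sh}$, and then of $\bar\eta$, over $\M_n$. The
latter defines an element of $\cG_n$. The statement follows from the functoriality of
specialization.
\hfill\qed\medskip

\subsection{Proof of Theorem \ref{thm:1}}

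The implications (a) $\Rightarrow$ (b) $\Rightarrow$ (c) are clear. Assume (c), let $p\geq5$ be
one of the primes which occur in it, and set $X:=X_p$, $K:=K_X$.

For an open normal subgroup $H\supset K$, the set of $\gamma\in\cG_n$ such that
$\gamma K\subset\alpha H$ is closed and nonempty, and it decreases with $H$. By compactness,
there is $\gamma$ with $\gamma K\subset\alpha K$. Represent $\gamma$ by an automorphism of
$\wh\pi_n$. Then $\alpha^{-1}\gamma$ induces a surjective endomorphism of
$\wh\pi_n/K=\pi_1^t(X)$. As this group is topologically finitely generated, the endomorphism is
an automorphism. By Theorem \ref{thm:3} and Lemma \ref{lem:lift}, its outer class is induced by
an element of $\cG_n$. Therefore the class of $\alpha$ in $\on{Out}(\wh\pi_n^{(p')})$ lies in
the image of $\cG_n$.

Let now $H$ be any open characteristic subgroup of $\wh\pi_n$. We may choose $p$ prime to its
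index. So the set of elements of $\cG_n$ which have the same image as $\alpha$ in
$\on{Out}(\wh\pi_n/H)$ is nonempty. These sets are closed and decrease with $H$, and
$\on{Out}(\wh\pi_n)=\varprojlim\on{Out}(\wh\pi_n/H)$. A last application of compactness proves
Theorem \ref{thm:1}.

\subsection{Proof of Theorem \ref{thm:2}}

Let $n=3$. For each $p$ there is a single curve $X$, and the conjugates of $K_X$ are the kernels
$K_\p$ attached to the places $\p$ of $\bar\QQ$ above $p$. If $H\supset K_\p$ is open, then the
curve $Y_H$ defined by $H$, marked by its cusps, has good reduction at $\p$, and so has $J_H$.
By the specialization theorem for $Y_H$, any normal subgroup of $H$ of index prime to $p$ also
contains $K_\p$. We need a converse, which is a variant of the criterion of Oda and Tamagawa
(\cite{Ta1}, \S5).

\begin{lemma}\label{lem:oda}
Let $p$ be odd and let $H\subset\wh\pi_3$ be open and normal. Assume that $J_{H_1}$ has good
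reduction at $\p$ for $H_1=H$ and for any $H_1\subset H$ of index $2$. Then $H\supset K_\p$.
\end{lemma}

{\em Proof.} Let $\cY$ be the stable marked model of $Y_H$, over a large enough complete discrete
valuation ring with residue field $\bar\FF_p$. The dual graph of its special fibre is a tree,
since $J_H$ has good reduction. Assume that this tree has two distinct leaves. By stability, each
of them has positive genus or carries at least two marked points. So it has a connected double
cover, \'etale away from the marked points. Glue these two covers to trivial covers of the other
components. We obtain a connected double cover of the special fibre, whose dual graph has a
cycle. It is tame and lifts to $\cY$. This gives a subgroup $H_1$ of index $2$ such that
$J_{H_1}$ has bad reduction, a contradiction.

So $\cY$ is smooth. The group $G=\wh\pi_3/H$ acts on $\cY$, and acts faithfully on the special
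fibre, since automorphism schemes of stable marked curves are unramified. The quotient $\cY/G$
is a smooth curve of genus $0$ with three disjoint sections. The map $\cY\to\cY/G$ is generically
\'etale along the special fibre. By purity it is \'etale away from the three sections, and by
Abhyankar's lemma it is tame along them. Hence $H\supset K_\p$.
\hfill\qed\medskip

The implications (a) $\Rightarrow$ (b) $\Rightarrow$ (c) $\Rightarrow$ (d) of Theorem
\ref{thm:2} are clear. Assume (d). Let $p\in P$ be odd and let $\p$ be a place above $p$. For an
open normal subgroup $H\supset K_\p$, the set of $\sigma\in G_\QQ$ such that $J_{\alpha H}$ has
good reduction at $\sigma\p$ is closed and nonempty. It decreases with $H$, since the Jacobian
of a curve is an isogeny factor of the Jacobian of any of its covers. So one $\sigma$ works for
all these $H$. Passing to normal cores, it works for any open subgroup containing $K_\p$.

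If $H\supset K_\p$ is open and normal, its subgroups of index $2$ contain $K_\p$. Lemma
\ref{lem:oda} then applies to $\alpha H$ and $\sigma\p$, and gives
$\alpha H\supset K_{\sigma\p}$. So $\alpha$ satisfies condition (c) of Theorem \ref{thm:1}. This
proves Theorem \ref{thm:2}.

\end{document}
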